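# Global motions of point charges in Wheeler–Feynman and Lorentz–Dirac electrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ point charges in three dimensions, interacting through their retarded and advanced Liénard–Wiechert fields, with or without radiation reaction. For like charges, all initial positions and velocities of small energy are attained by a solution on the whole time axis. This solution is unique among weakly relativistic motions if $N=2$, and for any $N$ if the speed of light is large relative to the given datum. For opposite charges we construct an open family of bound Wheeler–Feynman orbits. For $N\ge4$ uniqueness can fail at arbitrarily low energy: charges that start on a line, with velocities along it, can leave the line.

## 1. The problem and the results

### 1.1 Equations

Fix $N\ge2$, masses $m_i>0$, charges $e_i\ne0$, weights $\theta_\pm\ge0$ with $\theta_++\theta_-=1$, and $\rho\in\mathbb R$. We call these the *parameters*. Put
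$$\varepsilon=1/c,\qquad q_{ij}=e_ie_j/m_i,\qquad \tau_i=2\rho e_i^2\varepsilon^3/(3m_i).$$
For paths $x_i:\mathbb R\to\mathbb R^3$ write $v_i=\dot x_i$, $a_i=\ddot x_i$, $\gamma_i=(1-\varepsilon^2|v_i|^2)^{-1/2}$, $x_{ij}=x_i-x_j$ and $r_{ij}=|x_{ij}|$.

For $s=\pm$, the light-cone time $t^s_{ij}$, the distance $R$ and the unit vector $n$ are defined by
$$t^s_{ij}=t+s\varepsilon R,\qquad Rn=x_i(t)-x_j(t^s_{ij}).$$
A superscript $s$ means evaluation at $t^s_{ij}$. With $\alpha=\varepsilon v_i(t)$ and $\beta=\varepsilon v_j^s$, set
$$
\begin{aligned}
E&=\frac{(1-|\beta|^2)(n+s\beta)}{(1+s\,n\cdot\beta)^3R^2}+\varepsilon^2\,\frac{n\times((n+s\beta)\times a_j^s)}{(1+s\,n\cdot\beta)^3R},\\
G_{ij}&=q_{ij}\gamma_i\sum_s\theta_s\big[(1+s\,\alpha\cdot n)E-(\alpha\cdot E)(sn+\alpha)\big].
\end{aligned}\tag{1}
$$
Thus $G_{ij}$ is $\gamma_im_i^{-1}(\mathrm{Id}-\alpha\otimes\alpha)$ applied to the Lorentz force. In coordinate time the relativistic equations of motion are
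$$\gamma_i^2a_i-\tau_i\frac{d}{dt}(\gamma_i^3a_i)=\sum_{j\ne i}G_{ij}.\tag{2}$$
They include three classical theories:

- Wheeler–Feynman [1]: $\theta_\pm=\frac12$, $\rho=0$.
- Synge: $\theta_-=1$, $\rho=0$.
- Lorentz–Dirac: $\theta_-=1$, $\rho=1$.

A *solution* is a $C^2$ motion on all of $\mathbb R$ that has bounded acceleration and satisfies (2), with $a\in C^1$ if $\rho\neq0$. Its *datum* is $(x(0),v(0))$. Let
$$H=\sum_i\tfrac12m_i|v_i|^2+\sum_{i<j}\frac{|e_ie_j|}{r_{ij}}.$$
A solution is *slow* if $\sup_tH\le\delta c^2$. Here $\delta>0$ is a sufficiently small constant depending only on the parameters.

### 1.2 Previous results

Equation (2) is a neutral equation with unbounded state-dependent delays and advances. Bauer, Deckert and Dürr [2] state the two basic open questions for the Wheeler–Feynman theory: do solutions exist, and which data determine them? To my knowledge, the best results are the following.

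- **On a line.** Driver [3] proved existence and uniqueness for two identical charges moving symmetrically and starting far apart at rest; see also Hoag and Driver [4]. G. Bauer, and later Bauer, Deckert, Dürr and Hinrichs [5], proved existence for two repelling charges with asymptotic data.
- **In three dimensions.** The known global solutions are explicit ones, notably Schild's circular orbits [6]. For extended charges, [2] solves the equations on finite time intervals with prescribed continuations. The persistence theorem of Yang, Gimeno and de la Llave [7] requires a nondegenerate periodic orbit and does not cover conservative systems.
- **Retarded interactions.** There are existence and uniqueness results of Driver, Eder and Zhdanov [8], and an existence theorem on a line of Deckert and Hinrichs [9]. I claim no novelty for the purely retarded two-body case.
- **Non-uniqueness.** It was proved for a simplified model, with solutions not known to be global [10]. Bifurcations were observed numerically at speeds above $0.937c$ [11].

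### 1.3 New results

**Theorem 1 (existence).** Let all charges have the same sign. Every datum with $H\le\delta c^2/2$ is attained by a slow solution with Lipschitz acceleration. Every slow solution satisfies $\sup H\le2H(0)$ and $\int_{\mathbb R}|a|\,dt<\infty$.

**Theorem 2 (uniqueness).** Let all charges have the same sign.

(a) If $N=2$, every datum with $H\le\delta c^2/2$ has exactly one slow solution.

(b) For any $N$ and any datum with distinct positions, there is $c_0$ such that the datum has exactly one slow solution for each $c\ge c_0$.

**Theorem 3 (bound orbits).** Consider the Wheeler–Feynman equations with $N=2$ and $e_1e_2<0$. Let $\mathcal C$ be a compact set of data on which
$$h=\frac{m_1m_2|v_1-v_2|^2}{2(m_1+m_2)}+\frac{e_1e_2}{r_{12}}<0,\qquad L=x_{12}\times(v_1-v_2)\ne0 .$$
For $c\ge c_0(\mathcal C)$, each datum in $\mathcal C$ has exactly one slow solution. Along it, $h$ and $L$ stay within $O(1/c)$ of their initial values for all time. In particular, the charges neither collide nor escape.

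**Theorem 4 (non-uniqueness).** Let $N\ge4$, let all charges have the same sign, and let $m_1=m_2=m_3$ and $e_1\ne e_2$. For every $\delta'>0$ there is a solution with $\sup H\le\delta'c^2$ such that:

- at time $0$ all charges lie on one line and move along it;
- the charges do not lie on that line for all times.

Rotating this solution about the line gives a continuum of solutions with the same datum.

Theorems 1, 2 and 4 hold in all three theories. Theorem 4 shows that no smallness condition on the energy extends Theorem 2(a) to general $N$. I do not decide whether 2(a) extends to $N=3$, and I do not treat motions that are not slow.

### 1.4 Method

Our treatment of radiation reaction resembles S. Bauer's in the Vlasov–Poisson system [12]. He removes the highest derivative by using the equations of motion. It is replaced by the time derivative of the Coulomb force, written with the kernel $|z|^{-3}(\mathrm{Id}-3z\otimes z/|z|^2)$. Radiation then becomes a small bounded forcing of the Coulomb dynamics. We use an exact reduction, which corresponds to the formal slow-manifold series of [12], and include the delays in the forcing.

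The integral form of the non-runaway condition is classical; see Hale–Stokes and Spohn [13]. The exponential weight in Section 4 follows the idea of Ryabov's and Driver's special solutions of delay equations. Lemma 6 is a classical interaction Morawetz estimate.

## 2. Exact order reduction

The scaling $x\mapsto\lambda^2x(\cdot/\lambda^3)$, $c\mapsto c/\lambda$ preserves (2) and $H/c^2$. We may therefore work with bounded $H$ and small $\varepsilon$.

An *$M$-path* is a $C^2$ motion with bounded acceleration and $\sup H\le M$. Constants $C$, and the required smallness of $\varepsilon$, depend on $M$ and the parameters. Put $d=\min r_{ij}$ and $D=\max r_{ij}$.

On an $M$-path we have $|v|\le C$, $d\ge1/C$ and $\gamma_i=1+O(\varepsilon^2)$. The light-cone times exist uniquely, and
$$|t^s_{ij}-t|\le2\varepsilon r_{ij},\qquad |Rn-x_{ij}|\le C\varepsilon r_{ij},\qquad \frac{dt^s_{ij}}{dt}=\frac{1+s\,n\cdot\alpha}{1+s\,n\cdot\beta}=1+O(\varepsilon).\tag{3}$$
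By (1),
$$G_{ij}=q_{ij}\sum_s\theta_s\big[R^{-2}\mathsf A_s+\varepsilon^2R^{-1}\mathsf B_sa_j^s\big],\tag{4}$$
where $\mathsf A_s,\mathsf B_s$ are smooth functions of $(n,\alpha,\beta)$ and $\mathsf A_s(n,0,0)=n$. Let $f_{ij}=q_{ij}x_{ij}/r_{ij}^3$ and $f_i=\sum_{j\ne i}f_{ij}$. Then
$$|G_{ij}-f_{ij}|\le C\kappa_{ij},\qquad \kappa_{ij}:=\frac{\varepsilon}{r_{ij}^2}+\frac{\varepsilon^2}{r_{ij}}\sum_s|a_j^s|.\tag{5}$$

Define
$$S_i\varphi(t)=\int_0^\infty e^{-u}\varphi(t+\tau_iu)\,du .$$
This operator inverts $1-\tau_i\partial_t$ on bounded continuous functions. It does not increase $L^1$ norms, $L^\infty$ norms or Lipschitz constants. Since $\tau_i=O(\varepsilon^3)$, every weight $w>0$ with $|\dot w|\le Cw/\varepsilon$ satisfies
$$S_iw\le2w,\qquad \int w|S_i\varphi|\le2\int w|\varphi|.\tag{6}$$

For $M$-paths, (2) is therefore equivalent to
$$\gamma_i^3a_i=S_iP_i,\qquad P_i:=\sum_{j\ne i}G_{ij}+(\gamma_i^3-\gamma_i^2)a_i.\tag{7}$$
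We write this as $\ddot x=f(x)+\mathcal R[x]$, where
$$\mathcal R_i=(1-\gamma_i^3)a_i+S_iP_i-f_i=(1-\gamma_i^3)a_i+S_i\big[\tau_i\dot f_i+P_i-f_i\big].\tag{8}$$
Here, with $\hat x_{ij}=x_{ij}/r_{ij}$,
$$\dot f_{ij}=q_{ij}r_{ij}^{-3}(\mathrm{Id}-3\hat x_{ij}\otimes\hat x_{ij})(v_i-v_j).$$
If $M$-paths with uniformly bounded accelerations converge in $C^2_{\rm loc}$, their remainders $\mathcal R$ converge locally uniformly.

**Lemma 5.** Let $x$ be an $M$-path.

(a) $\|\mathcal R\|_p\le C\varepsilon\|d^{-2}\|_p+C\varepsilon^2\|a\|_p$ for $p=1,\infty$.

(b) If $\varepsilon\|a\|_\infty\le1$, then $\operatorname{Lip}\mathcal R\le C+C\varepsilon^2\operatorname{Lip}a$.

(c) If $x$ is a solution, then $|G_{ij}|\le C/r_{ij}$ and $|a|\le C/d$. If also $a$ is Lipschitz, then $|\dot a|\le C/d$ almost everywhere.

*Proof.* Part (a) follows from (5), the second form of (8), and the change of variables allowed by (3).

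Differentiating (4) gives $|\dot G_{ij}|\le C(1+\varepsilon^2\operatorname{Lip}a)/r_{ij}$. With the first form of (8), this proves (b).

For a solution, (a) gives $\|a\|_\infty\le C$, and so $|G_{ij}|\le C/r_{ij}$. For $\nu>0$ put $w=1/d+\nu$ and $U=\sup|a|/w<\infty$. By (6) and (7), $U\le C+C\varepsilon^2U$. Letting $\nu\to0$ gives $|a|\le C/d$.

If $a$ is Lipschitz, (b) gives $\operatorname{Lip}a\le C$. Hence $|\dot P_i|\le C/d+C\varepsilon^2|\dot a_i|$. Apply the same weighted argument to the derivative of (7). ∎

## 3. Existence

**Lemma 6.** Let all charges have the same sign, and let $\ddot x=f(x)+g$ on an interval $J$. Then $|\frac d{dt}\sqrt H|\le C|g|$, with $C$ depending only on the masses. If $H\le M$ on $J$, then
$$\int_Jd^{-2}\le C+C\int_J|g|.$$

*Proof.* The first claim follows from $\dot H=\sum m_iv_i\cdot g_i$.

The function $\Phi=\sum_{i<j}m_im_jr_{ij}$ is convex and has bounded gradient. So $|\dot\Phi|\le C$ and $\ddot\Phi\ge\nabla\Phi\cdot f-C|g|$. With $\hat x_{ii}=0$,
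$$\nabla\Phi\cdot f=\sum_{i<j}\frac{e_ie_j}{r_{ij}^2}\sum_lm_l\,\hat x_{ij}\cdot(\hat x_{il}-\hat x_{jl}).$$
Each inner term is nonnegative, because $z\mapsto z/|z|$ is monotone. The terms $l=i,j$ contribute $m_i+m_j$. Integrate over $J$. ∎

*Proof of Theorem 1.* Consider data with $H\le M_0$, and the set
$$\mathcal K=\{g\in C(\mathbb R;\mathbb R^{3N}):\ \|g\|_1\le1,\ \|g\|_\infty\le1,\ \operatorname{Lip}g\le L_0\}.$$
It is convex, and compact for locally uniform convergence.

For $g\in\mathcal K$, let $x^g$ solve the ordinary differential equation $\ddot x=f(x)+g$ with the given datum. By Lemma 6 it is a global $M$-path, with $M=M(M_0)$, and
$$\|d^{-2}\|_1+\|a\|_1+\|a\|_\infty\le C,\qquad \operatorname{Lip}a\le C+L_0.\tag{9}$$
Lemma 5 gives
$$\|\mathcal R[x^g]\|_1+\|\mathcal R[x^g]\|_\infty\le C\varepsilon,\qquad \operatorname{Lip}\mathcal R[x^g]\le C_1+C\varepsilon^2L_0.\tag{10}$$
Take $L_0=2C_1$. For small $\varepsilon$, the map $g\mapsto\mathcal R[x^g]$ sends $\mathcal K$ into itself. It is jointly continuous in $g$ and the datum. The Schauder–Tychonoff theorem gives a fixed point, and hence a solution.

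For a datum with $H\le\delta c^2/2$, scale to $H(0)=1$, so that $\varepsilon^2\le\delta/2$. Then (10) and Lemma 6 give $\sup H\le2$. The solution is therefore slow.

Now take any slow solution and scale to $\sup H=1$. Put $\Psi(t)=\int_{-t}^t|\mathcal R|$. For large $t$, the light-cone times of $[-t,t]$ lie in $[-2t,2t]$. Also $\int_JS_i|\varphi|\le\int_J|\varphi|+|\tau_i|\|\varphi\|_\infty$ for every interval $J$. So (5), (8) and Lemma 6 give
$$\Psi(t)\le C\varepsilon\,(1+\Psi(2t))\qquad\text{for all large }t.$$
Since $\Psi(t)\le Ct$, iteration yields $\|\mathcal R\|_1\le C\varepsilon$. Lemma 6 now gives $H(0)\ge\frac12$ and $a\in L^1$. ∎

## 4. Uniqueness

**Proposition 7.** For each $M$ there is $\eta>0$ with the following property, for charges of any signs. Let $x,\tilde x$ be solutions with $H\le M$ and the same datum. Suppose that $x$ has Lipschitz acceleration and satisfies $\varepsilon D(t)\le\eta\,d(t)$ for all $t$. Then $\tilde x=x$.

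*Proof.* The hypothesis forces $\varepsilon\le\eta$. Put $\ell=\varepsilon D$, so that $\varepsilon d\le\ell\le\eta d$ and $|\dot\ell|\le C\varepsilon$. Define
$$\xi=\tilde x-x,\qquad p=|\xi|/\ell+|\dot\xi|,\qquad \zeta=\min\{1,\,p+\ell|\ddot\xi|\}.$$
Let $\zeta^*(t)$ be the supremum of $\zeta$ over the window $|t'-t|\le4\ell(t)$. On this window, $\ell$ and $d$ are within a factor $2$ of their values at $t$. We claim that
$$|\tilde P_i-P_i|+|(\tilde\gamma_i^3-1)\tilde a_i-(\gamma_i^3-1)a_i|\le C\,(1/d+1/\tilde d)\,\zeta^*.\tag{11}$$

If $\zeta^*=1$, this follows from Lemma 5(c). If $\zeta^*<1$, then on the window
$$|\xi|\le2\ell\zeta^*\le2\eta d,\qquad |\dot\xi|\le\zeta^*,\qquad |\ddot\xi|\le2\zeta^*/\ell .$$
Hence $r_{ij}/2\le\tilde r_{ij}\le2r_{ij}$, and the light-cone times of both solutions lie in the window. Subtracting their defining equations gives $|\tilde t^s_{ij}-t^s_{ij}|\le C\varepsilon\ell\zeta^*$. Using $|a|+|\dot a|\le C/d$, we obtain
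$$|\tilde R\tilde n-Rn|\le C\ell\zeta^*,\qquad |\tilde\alpha-\alpha|+|\tilde\beta-\beta|\le C\varepsilon\zeta^*,\qquad |\tilde a_j(\tilde t^s_{ij})-a_j(t^s_{ij})|\le C\zeta^*/\varepsilon .$$
By (4), $|\tilde G_{ij}-G_{ij}|\le C\zeta^*/d$. The remaining terms of (11) are at most $C\varepsilon^2(|\ddot\xi|+|a||\dot\xi|)\le C\zeta^*/d$. This proves (11).

Put $W(t)=\exp\big(2|\int_0^t\ell^{-1}|\big)$ and $U=\sup\zeta/W\le1$. Then $\zeta^*\le CUW$. The weight $(1/d+1/\tilde d)W$ satisfies (6). So (7) and (11) give
$$|\ddot\xi|\le CU(1/d+1/\tilde d)W .$$

Where $p<1$ we have $\tilde d\ge d/2$. There $\ell|\ddot\xi|\le C\eta UW$ and $|\dot p|\le p/\ell+|\ddot\xi|$. Thus $\bar p=\min(1,p)$ satisfies $|\dot{\bar p}|\le(1+C\eta)UW/\ell$ almost everywhere. Since $\bar p(0)=0$,
$$\bar p\le\tfrac12(1+C\eta)UW .$$
Finally, $\zeta\le\bar p+C\eta UW$ everywhere. Hence $U\le(\frac12+C\eta)U$, and $U=0$ for small $\eta$. ∎

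*Proof of Theorem 2.* (a) Here $D=d$. Scale to $\delta c^2=1$ and apply Proposition 7 with $M=1$ and $\varepsilon=\sqrt\delta$.

(b) Constants may now depend on the datum. By Theorem 1, all slow solutions satisfy $H\le M:=2H(0)$. It suffices to prove that the solution of Section 3 satisfies $D/d\le C$ uniformly for small $\varepsilon$.

Let $\bar x$ be the Coulomb motion with this datum, and $V$ its potential energy. We use the identity of Illner–Rein and Perthame [14]. The quantity $Z=\frac12\sum m_i|\bar x_i-t\dot{\bar x}_i|^2+t^2V$ satisfies
$$\dot Z=tV\le Z/t\qquad(t>0).$$
So $V\le C/t$ for $t\ge1$, and all distances grow linearly. The velocities therefore converge to distinct limits $w_i$.

Let $4\nu=\min_{i\ne j}|w_i-w_j|$ and fix a large $t_0$. By (10) and continuous dependence, for small $\varepsilon$,
$$|x_i(t_0)-t_0w_i|<\nu t_0/2,\qquad |v_i(t_0)-w_i|<\nu/2 .$$
As long as all $|v_i-w_i|\le\nu$ on $[t_0,t]$, we have $d(t)\ge2\nu t$. It follows that
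$$|v_i(t)-w_i|\le\nu/2+C/(\nu^2t_0)+C\varepsilon<\nu .$$
So $d(t)\ge2\nu t$ for all $t\ge t_0$. The same argument applies to negative times. Since $D\le C(1+|t|)$ and $d\ge1/C$, the ratio $D/d$ is bounded. ∎

## 5. Bound orbits

*Proof of Theorem 3.* Constants may depend on $\mathcal C$. Put $r=r_{12}$ and $\Pi=m_1v_1+m_2v_2$. Let $\mathcal U$ be the set of states for which $(h,L,\Pi)$ lies in a small compact neighbourhood of its range on $\mathcal C$. On $\mathcal U$, the quantities $r$, $1/r$ and $|v|$ are bounded.

**A truncated equation.** Choose a smooth cutoff $\chi(x_{12},v)$, compactly supported in $\{x_{12}\ne0\}$ and equal to $1$ on $\mathcal U$. For $\|g\|_\infty\le1$ and $\operatorname{Lip}g\le L_0$, solve $\ddot x=\chi\,(f+g)$ with the given datum. Velocities and accelerations are uniformly bounded.

Here $S_i=\mathrm{Id}$, so the pointwise estimates behind Lemma 5(a,b) hold wherever $\chi\ne0$. As in Section 3, the map $g\mapsto\chi\mathcal R[x]$ has a fixed point. The resulting path has Lipschitz acceleration and satisfies (2) whenever its state is in $\mathcal U$. We show that it never leaves $\mathcal U$.

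**Conservation laws.** We need the conservation laws of the theory [1] in a form that does not assume the equations at other times. Use signature $(-+++)$ and put
$$z_i=(ct,x_i),\qquad p_i=m_i\gamma_i\dot z_i,\qquad z=z_1(t_1)-z_2(t_2).$$
Let $\delta_0$ be the Dirac distribution. Equation (2) has Fokker's form
$$\dot p_1=2\varepsilon e_1e_2\int\big[(\dot z_1\cdot\dot z_2)z-(z\cdot\dot z_1)\dot z_2\big]\delta_0'(z\cdot z)\,dt_2,$$
together with the equation obtained by exchanging $1$ and $2$.

For a Killing field $K$ of Minkowski space, put $K_i=K(z_i)$ and
$$\psi=2(K_1\cdot z)(\dot z_1\cdot\dot z_2)\delta_0'(z\cdot z)+(\dot K_1\cdot\dot z_2)\delta_0(z\cdot z).$$
Since $2(z\cdot\dot z_1)\delta_0'=\partial_{t_1}\delta_0$, the first equation gives
$$\frac d{dt_1}\Big[K_1\cdot p_1+\varepsilon e_1e_2\int(K_1\cdot\dot z_2)\,\delta_0\,dt_2\Big]=\varepsilon e_1e_2\int\psi\,dt_2 .$$
The Killing equation gives $K_1\cdot z=K_2\cdot z$ and $\dot K_1\cdot\dot z_2=-\dot K_2\cdot\dot z_1$. So exchanging the particles changes the sign of $\psi$. Define
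$$\Omega_K(t)=\sum_{i\ne j}\int(K_i\cdot\dot z_j)\,\delta_0\,dt_j\Big|_{t_i=t}-\iint(\mathbf 1_{t_1<t}-\mathbf 1_{t_2<t})\,\psi\,dt_1dt_2 .$$
Then $Q_K=\sum_i K_i\cdot p_i+\varepsilon e_1e_2\Omega_K$ is constant on every interval on which (2) holds.

**Estimates.** Suppose that the state at time $t$ is in $\mathcal U$. The integrals in $\Omega_K$ involve only $|ct_i-ct|\le2r$, and they do not depend on the parametrization. With $ct_i$ as parameter, the spatial paths have first derivatives $O(\varepsilon)$ and second derivatives $O(\varepsilon^2)$.

The zeros of $z\cdot z$ are uniformly simple in each variable. One integration by parts therefore expresses $\Omega_K$ through point values and single integrals of smooth functions of the paths and these derivatives. Consequently, for the ten standard Killing fields centred at $z_1(t)$, the number $\Omega_K$ equals its value for two charges at rest, up to $O(\varepsilon)$. In particular $\Omega_K=O(1)$.

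For $K=(-1,0,0,0)$ that static value is
$$\frac2r+\int u\,\partial_u\delta_0(r^2-u^2)\,du=\frac1r .$$
So, with $m=m_1+m_2$, the conserved four-momentum $\mathsf P=p_1+p_2+O(\varepsilon)$ satisfies
$$c\,\mathsf P^0=mc^2+\frac{|\Pi|^2}{2m}+h+O(\varepsilon),\qquad (\mathsf P^1,\mathsf P^2,\mathsf P^3)=\Pi+O(\varepsilon).$$

The angular momentum bivector about $z_1(t)$ is $\mathsf L=(z_2-z_1)\wedge p_2+O(\varepsilon)$. The trivector $\mathsf L\wedge\mathsf P$ does not depend on the centre, so it is conserved. Moreover,
$$\varepsilon\,\mathsf L\wedge\mathsf P=\varepsilon\,(z_2-z_1)\wedge p_2\wedge p_1+O(\varepsilon).$$
Up to sign, its components with a time index are those of $m_1m_2L+O(\varepsilon)$.

Thus $(h,L,\Pi)$ stays within $C\varepsilon$ of its initial value as long as the state stays in $\mathcal U$. For small $\varepsilon$ it therefore stays in $\mathcal U$ for all time. Uniqueness follows from Proposition 7, as in Theorem 2(a). ∎

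## 6. Non-uniqueness

The mechanism is a feedback loop. Charges $1,2,3$ undergo three nearly head-on collisions, a time $T$ apart. Each collision multiplies small transverse velocities by a factor of order $T$. The advanced radiation of the last collision is reflected by the distant charge $4$ and returns before the first collision. We tune $T$ so that this loop sustains itself.

### 6.1 The construction

Time reversal exchanges $\theta_\pm$ and changes the sign of $\rho$, so we may assume $\theta_+>0$. Choose the unit of mass so that $m_1=m_2=m_3=1$. For $k=1,2,3$ set
$$(i_k,j_k)=(1,2),(2,3),(1,2),\qquad w_k=1,2,1,\qquad \lambda_k=2e_{i_k}e_{j_k},\qquad \mu_k=2w_k^3/\lambda_k.$$
Put
$$\mu=\tfrac18\mu_1\mu_2\mu_3,\qquad \Lambda=\tfrac98,\qquad p(z)=z-z^2+\tfrac{z^3}2-\tfrac{z^4}{12}+\tfrac{z^5}{120},$$
$$\Gamma=\frac{\mu\,\theta_+^2e_4^2(e_1-e_2)^2\,p(2/9)}{m_4\Lambda}>0 .$$

For $\sigma\in[0,2]$ and $\vartheta\in[1/(2\Gamma),2/\Gamma]$, let $T=\vartheta\varepsilon^{-6}$. We consider planar motions $x_i=(X_i,T^{-2}y_i,0)$. The data of the first four charges are
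$$X(0)=\big(-\tfrac T2,\,0,\,\tfrac{5T}2,\,\tfrac{\Lambda T}\varepsilon\big),\quad \dot X(0)=(1,0,-1,0),\quad y(0)=0,\quad \dot y(0)=(\sigma T^{-3},0,0,0).$$
Any charge $j\ge5$ starts at rest at $(j\exp T,0,0)$. The energies of these data are uniformly bounded. Define
$$\|\varphi\|=\int_{\mathbb R}e^{-|t|/T}|\varphi|\,dt,\qquad \mathcal N=\sigma+\sum_{i\le4}\|\ddot y_i\|,\qquad \mathcal A=\dot y_1(3T).$$

**Proposition 8.** Consider a sequence of planar fixed points from Section 3 with these data. Suppose that $\varepsilon\to0$, $\mathcal N=1$ and $(\sigma,\vartheta,\mathcal A)\to(\sigma_*,\vartheta_*,A)$. Then
$$\sigma_*+2|A|=1,\qquad A=\tfrac12\mu\sigma_*+\vartheta_*\Gamma A.\tag{12}$$

*Proof of Theorem 4, given Proposition 8.* Restrict $\mathcal K$ to planar forcings; the map of Section 3 preserves this subset. Let $\pi$ denote the nearest-point projection onto the relevant parameter interval. With $\mathcal N$ and $\mathcal A$ evaluated on $x^g$, the map
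$$(g,\sigma,\vartheta)\mapsto\big(\mathcal R[x^g],\ \pi(\sigma+1-\mathcal N),\ \pi(\vartheta+\mathcal A)\big)$$
is a continuous self-map of a compact convex set. So it has a fixed point for every small $\varepsilon$. This gives a solution with $\sup H\le C\le\delta'c^2$.

If $\sigma=0$, then $\mathcal N\ge1$. The datum is then collinear and the solution is not, which proves the theorem after rescaling.

Suppose instead that $\sigma>0$ along a sequence $\varepsilon\to0$. Since $\mathcal N\ge\sigma$, a fixed point has $\sigma\le1$. Hence $\mathcal N=1$.

The equation for $\vartheta$ leaves three cases: $\mathcal A=0$; or $\vartheta\Gamma=\frac12$ and $\mathcal A\le0$; or $\vartheta\Gamma=2$ and $\mathcal A\ge0$. In each case $(\vartheta\Gamma-1)\mathcal A\ge|\mathcal A|/2$.

Since $\mathcal N=1$ bounds $\mathcal A$, we may pass to a convergent subsequence. The second equation of (12) gives
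$$0=\tfrac12\mu\sigma_*+(\vartheta_*\Gamma-1)A\ge\tfrac12\mu\sigma_*+\tfrac12|A| .$$
This contradicts the first equation. ∎

### 6.2 Proof of Proposition 8

We pass to subsequences freely. For a function with $y(0)=0$, put $[y]=|\dot y(0)|+\|\ddot y\|$. Integration from $0$ and Fubini's theorem give
$$e^{-|t|/T}\big(|\dot y|+|y|/T\big)\le2[y],\qquad \|\dot y\|/T+\|y\|/T^2\le4[y].\tag{13}$$
By hypothesis, $[y_i]\le1$ for $i\le4$. Let $I=[-T\log^2T,\,T\log^2T]$, and note that $\varepsilon\log^mT\to0$ for every $m$.

**Step 1. The motion along the line.** Velocities are bounded, so on $I$
$$\varepsilon r_{i4}=(\Lambda+o(1))T\qquad(i\le3).$$
We claim that there are times $t_k=(k-\frac12+o(1))T$, $k=1,2,3$, with the following properties. Write
$$d_0(t)=1+\min_k|t-t_k|,\qquad U_k=[t_k-\sqrt T,\,t_k+\sqrt T].$$

- On $I$, $d\ge d_0/C$.
- On $U_k$, all distances other than $r_{i_kj_k}$ are at least $T/C$.
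- $r_{i_kj_k}(t_k+u)\to r_k(u)$ locally uniformly, where $\ddot r_k=\lambda_k/r_k^2$, $\dot r_k(0)=0$ and $\dot r_k(\pm\infty)=\pm w_k$.

To prove this, compare the motion with the lines $t-T/2$, $0$ and $5T/2-t$, sorted at each time in increasing order. They cross at $T/2$, $3T/2$ and $5T/2$. Suppose that at time $(k-1)T$ the quantities $X_i/T$ and $\dot X_i$, $i\le3$, agree with those of the sorted lines up to $o(1)$. This holds for $k=1$.

Work on $[(k-1)T,kT]$, for as long as all distances other than $r_{i_kj_k}$ exceed $T/10$. By (10), all forces other than the Coulomb force within the pair have $L^1$ norm $o(1)$. So the third charge and the centre of the pair keep their velocities up to $o(1)$.

By (13), the physical transverse displacements are $O(1/T)$. Since $d\ge1/C$, the difference $r=X_{j_k}-X_{i_k}$ stays positive and bounded away from $0$. It solves $\ddot r=\lambda_k/r^2$ up to an error that is $o(1)$ in $L^1$. Hence
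$$\dot r^2+2\lambda_k/r=w_k^2+o(1).$$
Thus $|\dot r|\ge w_k/2$ where $r\ge4\lambda_k/w_k^2$, and $|\dot r|=w_k+o(1)$ where $r\ge\sqrt T$. In the region $r\le4\lambda_k/w_k^2$, continuous dependence gives convergence to the unperturbed bounce, which takes a bounded time. Let $t_k$ minimize $r$.

The pair therefore exchanges velocities up to $o(1)$, and the motion follows the sorted lines up to $o(T)$. The other distances stay above $(\frac12-o(1))T$. This closes the argument on the interval and gives the hypothesis for $k+1$.

On $I\setminus[0,3T]$ the lines diverge. While the distances exceed half of those between the lines, the Coulomb forces integrate to $O(1/T)$. The velocities then change by $o(1)$, so this lower bound persists. The claim follows.

**Step 2. The transverse force.** Let $\perp$ denote $T^2$ times the second component. Use
$$n\times((n+s\beta)\times a)=(n\cdot a)(n+s\beta)-(1+s\,n\cdot\beta)a .$$
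Then (1) expresses $G_{ij}$ as a combination of $n,\alpha,\beta,a_j^s$ with scalar coefficients. Reading these off gives
$$
\begin{aligned}
G_{ij}^\perp=q_{ij}\sum_s\theta_s\Big[&\frac{y_i-y_j^s}{R^3}+\frac{s\varepsilon\dot y_j^s}{R^2}-(1+O(\varepsilon))\frac{\varepsilon^2\ddot y_j^s}{R}\\
&+O(\kappa_{ij})\Big(\frac{|y_i|+|y_j^s|}{R}+\varepsilon|\dot y_i|+\varepsilon|\dot y_j^s|\Big)\Big].
\end{aligned}\tag{14}
$$

All weights below are at most $CT^3e^{-|t|/T}$, and all transverse forces are $O(T^2)$. So times outside $I$ contribute $O(T^{-m})$, for every $m$, to their weighted integrals. By Lemma 5(c), the same is true of the forces exerted by the charges $j\ge5$. We omit these contributions.

**Step 3. Interaction with charge 4.** Let one of $i,j$ be $4$ and the other at most $3$. Define
$$\mathcal M_{ij}y=\mathbf 1_I\sum_s\theta_s\Big[\ddot y-\frac{s\dot y}{\Lambda T}+\frac y{(\Lambda T)^2}\Big](t^s_{ij}),\qquad F_{ij}=-\frac{\varepsilon^3q_{ij}}{\Lambda T}\,S_i\mathcal M_{ij}y_j .$$
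On $I$ the delays are at most $2T$. So (3), (6) and (13) give $\|F_{ij}\|\le C\varepsilon^3T^{-1}[y_j]$. By (9),
$$\int_I\kappa_{ij}\le C\varepsilon^3T^{-1}\log^2T .$$
From (13) and (14) we obtain, on $I$,
$$G_{ij}^\perp=-\frac{\varepsilon^3q_{ij}}{\Lambda T}\mathcal M_{ij}y_j+\mathcal E_{ij}+O(\kappa_{ij})\Big(\frac{|y_i|}T+|\dot y_i|\Big),\qquad \|\mathbf 1_I\mathcal E_{ij}\|=o(\varepsilon^3/T)\,[y_j].\tag{15}$$

Insert this into (7) for $i=4$. The error terms containing $y_4$ have norm $o(1)[y_4]$ and can be absorbed. Therefore
$$[y_4]\le C\varepsilon^3/T,\qquad \Big\|\ddot y_4-\sum_{j\le3}F_{4j}\Big\|=o(\varepsilon^3/T),\qquad \|F_{i4}\|\le CT^{-3}\quad(i\le3).\tag{16}$$

**Step 4. A weighted estimate for charges 1, 2, 3.** Put
$$\omega(t)=e^{-|t|/T}\prod_{k=1}^3\big(1+(t_k-t_+)_+\big),\qquad \|\varphi\|_\omega=\int\omega|\varphi|,\qquad Z=1+\sum_{i\le3}\|\ddot y_i\|_\omega .$$
The weight is nonincreasing in $|t|$ on each half-line, and $|\dot\omega|\le4\omega$. For $t'$ between $0$ and $t$,
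$$|t-t'|\,\omega(t)\le d_0(t)\,\omega(t').$$
For $t<0$ this holds because $|t|\le d_0(t)$. For $t>0$, use the factor of $\omega$ belonging to the $t_k$ nearest to $t$. Integrating $\ddot y_i$ from $0$ now gives
$$\omega|\dot y_i|\le CZ,\qquad \omega|y_i|\le CZd_0\qquad(i\le3).\tag{17}$$
These bounds also hold with $Z$ replaced by $Z(t)$, in which the integrals run only between $0$ and $t$.

Let $i,j\le3$, $t\in I$ and $r=r_{ij}(t)$. If $|t'-t|\le2\varepsilon r=o(T)$, then at most one factor of $\omega$ changes by a ratio greater than $2$. Hence $\omega(t)\le C(1+\varepsilon r)\omega(t')$. By (17),
$$\omega(t)|\dot y_j^s|\le C(1+\varepsilon r)Z,\qquad \omega(t)|y_j^s-y_j(t)|\le C\varepsilon r(1+\varepsilon r)Z .$$
With (14) and $d_0\le Cr$, this gives
$$\omega|G_{ij}^\perp-f_{ij}^\perp|\le C(1+\varepsilon r)\kappa_{ij}Z+C\varepsilon^2\sum_s(\omega|\ddot y_j|)(t^s_{ij}).$$
By (9) and Step 1,
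$$\int_I(1+\varepsilon r)\kappa_{ij}\le C\varepsilon+C\varepsilon^2\log T=o(1).$$
Also $\omega|\dot f_{ij}^\perp|\le CZr^{-3}$.

Now use (6), (7), (15), (16) and $S_if_{ij}=f_{ij}+\tau_iS_i\dot f_{ij}$. For $i\le3$ we obtain
$$\ddot y_i=\sum_{j\le3,\ j\ne i}e_ie_j\frac{y_i-y_j}{r_{ij}^3}+F_{i4}+\mathcal E_i,\qquad \|\mathcal E_i\|_\omega=o(Z),\qquad \|F_{i4}\|_\omega\le C.\tag{18}$$
After multiplication by $\omega$, each Coulomb term is at most $Cr_{ij}^{-2}Z(t)$ on $I$. Since $\int d^{-2}\le C$, Gronwall's inequality on each half-line gives $Z\le C+o(Z)$. Hence $Z\le C$.

It follows that all terms on the right of (18) have $\omega$-norm $o(1)$, with two exceptions:

- the Coulomb term of the pair $(i_k,j_k)$ on $U_k$;
- the term $F_{i4}$ for $t\le t_1-\sqrt T$.

For the second point, note that $\omega\le CT^{5/2}e^{-|t|/T}$ when $t\ge t_1-\sqrt T$.

**Step 5. Amplification by the collisions.** On $U_k$ put $u=t-t_k$ and $u_-=\max(-u,0)$. There $\omega$ is comparable to $T^{3-k}(1+u_-)$. Let
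$$Y(u)=T^{3-k}(y_{i_k}-y_{j_k})(t_k+u).$$
By Step 4,
$$\ddot Y=\lambda_kY/r_{i_kj_k}^3+\mathcal E,\qquad \int_{|u|\le\sqrt T}(1+u_-)|\mathcal E|\to0 .$$
By (17), $Y$ is bounded for $u\le0$, $\dot Y$ is bounded, and
$$(1+u_-)|Y|/r_{i_kj_k}^3\le C(1+|u|)^{-2}.\tag{19}$$

So $Y$ converges in $C^1_{\rm loc}$ to a solution $Y_\infty$ of $\ddot Y=\lambda_kY/r_k^3$ that is bounded at $-\infty$. Two independent solutions are $r_k$ and $r_k(\dot r_k+w_k)$, and only the second is bounded at $-\infty$. Thus, for some real $b_k$,
$$Y_\infty=b_k\frac{w_k}{\lambda_k}\,r_k(\dot r_k+w_k),\qquad \dot Y_\infty=b_k\frac{w_k}{2\lambda_k}(\dot r_k+w_k)^2 .$$
Here $Y_\infty-u\dot Y_\infty\to b_k$ as $u\to-\infty$, and $\dot Y_\infty\to\mu_kb_k$ as $u\to+\infty$. Since $(Y-u\dot Y)'=-u\ddot Y$, the bound (19) and dominated convergence give
$$(Y-u\dot Y)(-\sqrt T)\to b_k,\qquad \dot Y(\sqrt T)\to\mu_kb_k,\qquad \int_{|u|\le\sqrt T}|\ddot Y|\to\mu_k|b_k|.\tag{20}$$

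By (17), all three velocities are $o(T^{k-3})$ on entering $U_k$. The accelerations of $y_{i_k}+y_{j_k}$ and of the third charge have $L^1(U_k)$ norm $o(T^{k-3})$. So, on leaving $U_k$, the quantity $T^{3-k}\dot y$ tends to $\mu_kb_k/2$ for $i_k$, to $-\mu_kb_k/2$ for $j_k$, and to $0$ for the third charge. At that time $T^{3-k}y=O(\sqrt T)$.

For $k=1,2$, consider $T^{2-k}\big(y_i+(t_{k+1}-t)\dot y_i\big)$ between $U_k$ and $U_{k+1}$. It starts at $T^{3-k}\dot y_i+o(1)$. Its derivative is bounded by $C\omega|\ddot y_i|$, so it changes by $o(1)$. After $U_3$, the accelerations have $\omega$-norm $o(1)$. Therefore
$$b_2=-\tfrac12\mu_1b_1,\qquad b_3=-\tfrac12\mu_2b_2,\qquad A=\tfrac12\mu_3b_3=\mu b_1.\tag{21}$$

Before $U_3$ we have $\omega\ge\sqrt T\,e^{-|t|/T}$. So for $i\le3$, only $U_3$ contributes to the limit of $\|\ddot y_i\|$. By (20), these limits are $|A|$, $|A|$ and $0$. Together with (16) and $\mathcal N=1$, this proves $\sigma_*+2|A|=1$.

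**Step 6. The returning signal.** Now put $u=t/T$. Say that a sequence of functions $y$ with $y(0)=0$ has *profile* $(Y,u_0)$, where $u_0>0$, if:

- $[y]\le C$ and $\dot y(0)\to0$;
- $y(Tu)/T\to Y(u)$ locally uniformly;
- $\int_{TJ}|\ddot y|\to0$ for each compact $J\subset(-\infty,u_0)$.

Then $Y=0$ on $(-\infty,u_0]$. Define
$$\mathsf JY(u)=\Lambda^{-1}\int_{-\infty}^uY,\qquad \mathsf MY(u)=\sum_s\theta_s\big[(1-s\mathsf J+\mathsf J^2)Y\big](u+s\Lambda).$$

*Claim.* Let $y$ have profile $(Y,u_0)$ with $u_0>\Lambda$. Then the solution of $\ddot z=S_i\mathcal M_{ij}y$, $z(0)=\dot z(0)=0$, has profile $(\mathsf MY,u_0-\Lambda)$.

Indeed, $[z]\le C$ as in Step 3. The second derivatives of $y(Tu)/T$ are bounded in $L^1_{\rm loc}$ and converge to $Y''$ as measures. By (3) and Step 1, $t^s_{ij}(Tu)/T\to u+s\Lambda$ in $C^1_{\rm loc}$. In the variable $u$, the operator $S_i$ is an approximate identity.

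So the second derivative of $z(Tu)/T$ converges to $(\mathsf MY)''$ as a measure. It converges to $0$ in $L^1_{\rm loc}(-\infty,u_0-\Lambda)$, and this interval contains $0$. Integrating twice from $0$ proves the claim.

Let $\phi(u)=(u-\frac52)_+$. By Step 5, the functions $y_1,y_2,y_3$ have profiles $A\phi$, $-A\phi$ and $0$, with $u_0=\frac52$. By (16) and the claim, $T\varepsilon^{-3}y_4$ has profile
$$\Big(-\frac{e_4(e_1-e_2)A}{m_4\Lambda}\,\mathsf M\phi,\ \frac{11}8\Big).$$
Since $\frac{11}8>\Lambda$, the claim applies again. Let $\ddot z=F_{14}-F_{24}$ with $z(0)=\dot z(0)=0$. Using $\varepsilon^6T=\vartheta$, we find that $T^3z$ has profile
$$\Big(\vartheta_*\frac{e_4^2(e_1-e_2)^2A}{m_4\Lambda^2}\,\mathsf M^2\phi,\ \frac14\Big).$$
At $u=\frac12$, only the doubly advanced term of $\mathsf M^2\phi$ is nonzero. Its value is
$$\mathsf M^2\phi(\tfrac12)=\theta_+^2\big[(1-2\mathsf J+3\mathsf J^2-2\mathsf J^3+\mathsf J^4)\phi\big](\tfrac{11}4)=\theta_+^2\Lambda\,p(2/9).$$
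Hence $T^2z(t_1)\to\vartheta_*\Gamma A/\mu$.

Finally, (20) and Step 4 give
$$b_1=\lim T^2\Big(t_1\sigma T^{-3}+\int_0^{t_1-\sqrt T}(t_1-t)(\ddot y_1-\ddot y_2)\,dt\Big)=\frac{\sigma_*}2+\frac{\vartheta_*\Gamma A}{\mu}.$$
Since $A=\mu b_1$ by (21), this is the second equation of (12). ∎
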